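\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn}{Notation}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{From Marked Variables to Lost Information:\\ Locating the Reconstruction Threshold in Random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much the distant part of a uniformly random solution of a random $k$-CNF reveals about a single variable. For large $k$, we prove that the answer changes from nothing to a constant amount at clause density
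\[
\alpha=\frac{2^k}{k}\bigl(\ln k+\ln\ln k+O(1)\bigr).
\]
This is where statistical physics places the reconstruction, or dynamical, transition. Non-reconstruction was previously known for $\alpha\le 2^k/k^c$, with $c$ an unspecified constant.

The proof loosely resembles the marking method for sparse CNFs but works at densities at which the Lov\'asz local lemma does not apply. We use a random marking that depends on the boundary condition, and show that it spreads to almost every variable as the boundary recedes. The remaining influence of the boundary then decays exponentially, because the signs of the clauses cancel it.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}

Let $\Phi$ be a random $k$-CNF with $n$ variables and about $\alpha n$ clauses, and let $\sigma$ be a uniformly random satisfying assignment. Suppose that we are shown $\Phi$ and the values of all variables at distance at least $r$ from a variable $v$. The \emph{reconstruction problem} asks whether these values still help us guess $\sigma_v$ when $r$ is large.

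In the cavity method, the onset of reconstruction defines the \emph{dynamical} or \emph{clustering} transition. Beyond it, the uniform measure on solutions is expected to split into exponentially many pure states \cite{MM06,KMRSZ07}. For large $k$ the transition is predicted \cite{KMRSZ07,MRS08} to lie at
\begin{equation}\label{e:pred}
\alpha_d(k)=\frac{2^k}{k}\bigl(\ln k+\ln\ln k+\gamma+o_k(1)\bigr)
\end{equation}
for a constant $\gamma$.

One direction is understood. Slightly above $2^k\ln k/k$, most variables of a typical solution are frozen \cite{ACO08}, and their values can be read off from far away. The other direction is known for symmetric problems such as not-all-equal SAT \cite{MRT11}, whose variables have exactly uniform marginals. In $k$-SAT the marginal of a variable depends on the signs of the clauses around it, and that theory does not apply. Chen, Lonkar, Wang, Yang and Yin \cite{CLWYY25} proved non-reconstruction for $\alpha\le 2^k/k^c$ and pointed out that the predicted threshold had no rigorous proof.

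\begin{qn}
Is random $k$-SAT non-reconstructible all the way up to the density \eqref{e:pred}?
\end{qn}

We answer this affirmatively, up to the value of $\gamma$. A related work is that of Chen, Mani and Moitra \cite{CMM22}, who used marked variables to study connectivity, looseness and sampling at densities up to about $2^{k/6}$.

\subsection{Main results}

Throughout, $k$ is a sufficiently large constant and $n\to\infty$.

\begin{notn}
We use the following conventions.
\begin{itemize}
\item A formula $\Phi\sim\Phi_k(n,m)$ has $m$ independent clauses, each uniform among the clauses on $k$ distinct variables. Fix $\alpha>0$. A sequence $m=m(n)$ is \emph{admissible} if $m/n\to\alpha$. We put $d=k\alpha$ and $\lambda=d/2^k$.
\item $Z(\Phi)$ is the number of solutions, $\mu=\mu_\Phi$ is the uniform distribution on them, and $\sigma\in\{\pm1\}^n$ is drawn from $\mu$. For a literal or clause $c$, we write $\mu(c)$ for the probability that $c$ is satisfied. If $\Phi$ is unsatisfiable, quantities that involve $\sigma$ are set to zero.
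\item Two variables are adjacent if they share a clause. We write $\avg_v$ and $\avg_\ell$ for averages over all variables and all literals.
\item The terms $o(1)$ and ``w.h.p.'' refer to $n\to\infty$ with all other parameters fixed.
\end{itemize}
\end{notn}

\begin{defn}[Reconstruction]
Let $\eta_r(v)=\eta_r(v;\Phi,\sigma)$ be the conditional probability under $\mu$ that $v$ is $+1$, given that all variables at distance at least $r$ from $v$ agree with $\sigma$. Put
\[
\xi_r=\E\,\bigl|\eta_r(v)-\mu(\sigma_v=+1)\bigr|,
\]
which by symmetry does not depend on $v$. The model is \emph{non-reconstructible} if $\lim_{r\to\infty}\limsup_{n\to\infty}\xi_r=0$.
\end{defn}

Equivalently, $\xi_r$ is the expected total variation distance between the joint law of $\sigma_v$ and the distant variables and the product of their two marginal laws. This is the definition used in \cite{MRT11,CLWYY25}.

\begin{thm}[Non-reconstruction]\label{t:below}
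For every sufficiently large $k$ there is $r_0=r_0(k)$ such that the following holds. If
\[
\alpha\le\frac{2^k}{k}\,(\ln k+\ln\ln k-2),
\]
then for every admissible $m$ and every $r\ge r_0$ we have $\limsup_{n}\xi_r\le 2\cdot2^{-k(r-r_0)/4}$.
\end{thm}

This is our main result. It is complemented by a bound in the other direction, which sharpens a known argument.

\begin{thm}[Reconstruction]\label{t:above}
For every sufficiently large $k$, if
\[
\frac{2^k}{k}\,(\ln k+\ln\ln k+3)\le\alpha\le2^{k-1},
\]
then for every admissible $m$ and every $r$ we have $\liminf_n\xi_r\ge1/40$.
\end{thm}

Together the theorems confirm both growing terms of \eqref{e:pred}. They do not determine the constant, which they confine to $[-2,3]$, and they say nothing about small $k$.

\subsection{Main techniques}

The \emph{marking} in \cite{CMM22}, following Moitra \cite{Moi19}, is a set of variables that meets each clause in many places. Marked variables are \emph{locally uniform}: they stay close to fair coins under the relevant conditioning. A clause with many of them is very likely to be satisfied by one, so it transmits little information. A small set of bad variables is handled separately. In \cite{CMM22}, local uniformity comes from the local lemma. Our argument has a similar mechanism but another source of uniformity.

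We let the marking be random and depend on the boundary. Given the boundary at distance $r$, the variable $v$ is a coin of bias $\eta=\eta_r(v)$. Such a coin can be tossed in two stages. With probability $2\min\{\eta,1-\eta\}$ we \emph{mark} it and toss it fairly, and otherwise we give it its more likely value. Marked variables are then exactly uniform, and the difficulty is to show that there are many of them.

For $r=1$, the marked variables are those that can be flipped on their own. They have density about $e^{-\lambda}$, which near the threshold is only of order $1/(k\ln k)$. Marked variables at depth $r$ weaken the clauses that contain them, and this produces more marked variables at depth $r+1$. We show that for $\lambda\le\ln k+\ln\ln k-2$ the growth continues until almost everything is marked (Lemma~\ref{l:marking}). To prove this on the actual formula, we add one variable and compare the two uniform measures. The comparison needs only an \emph{upper} bound on the ratio of the numbers of solutions, which follows from Chebyshev's inequality.

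A dense marking makes the influence of the boundary small, but it does not make it tend to zero. The absolute influences of the neighbours of a variable sum to about $k\lambda$, so a percolation bound is not enough. We use the signs instead (Lemma~\ref{l:contraction}). Conditioning on a solution biases the sign of a literal only slightly, so the contributions of different clauses nearly cancel. The exception is a clause made of bad literals, whose marginals are close to zero. We bound the number of bad literals in terms of the very error that we are trying to contract, and this closes the recursion.

\subsection{Previous work}

\subsubsection{Reconstruction}
Sly \cite{Sly09} located the reconstruction threshold for colourings of trees to the same precision as our theorems. Gerschenfeld and Montanari \cite{GM07} gave a criterion for passing from trees to random graphs in symmetric models. Montanari, Restrepo and Tetali \cite{MRT11} used it to find the leading order of the threshold for a class of balanced constraint satisfaction problems.

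Our two stages, first making the bias small and then contracting it, follow \cite{Sly09,MRT11}, and our scalar recursion is a cruder form of Sly's. The two-stage coin is the erasure decomposition of coding theory \cite{RU08}. What is new is that we carry out both stages on the uniform measure of an asymmetric model with hard constraints.

\subsubsection{Correlation decay in random \texorpdfstring{$k$}{k}-SAT}
Uniqueness under worst-case boundary conditions holds only for $d\le(2+o_k(1))\ln k$ \cite{MS07,CCG25}. Talagrand \cite{Tal01} used a cavity contraction to analyse the model at high temperature, and adding a variable or a clause is the standard cavity device. Coja-Oghlan, M\"uller and Ravelomanana \cite{CMR22} proved a contraction for Belief Propagation on the limiting tree near the uniform point. They applied it at positive temperature, under an assumption on long-range correlations. The bound $2^k/k^c$ of \cite{CLWYY25}, obtained by a coupling, is the best previous result on non-reconstruction that we know of. For recent work on the related problems of sampling and connectivity, see \cite{HLY26,WYYZ26}.

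\subsubsection{Frozen variables}
Achlioptas and Coja-Oghlan \cite{ACO08} proved that typical solutions are mostly frozen above $(1+o_k(1))2^k\ln k/k$. This already gives Theorem~\ref{t:above} to leading order, and our proof of it uses their transfer from the planted model.

\subsection{Open questions}

The cavity method predicts a sharp constant; see \cite{BS20} for its numerical study in related models.

\begin{conj}
There is a constant $\gamma$ such that random $k$-SAT passes from non-reconstruction to reconstruction at the density \eqref{e:pred}.
\end{conj}

Non-reconstruction is a statement about typical boundaries at a fixed distance, and it does not by itself give a sampler. The following question, raised in \cite{CLWYY25}, is not answered here.

\begin{qn}
Can an almost uniform solution be sampled in polynomial time throughout the non-reconstructible phase?
\end{qn}

\subsection{Organization}
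Section~\ref{s:below} proves Theorem~\ref{t:below}. After some preliminaries we state the marking and contraction lemmas, deduce the theorem from them, and then prove each in turn. Section~\ref{s:above} proves Theorem~\ref{t:above}. Two short calculations are deferred to Appendix~\ref{a:calc}.

\section{Below the threshold}\label{s:below}

In this section $\lambda\le\lambda_0:=\ln k+\ln\ln k-2$.

\subsection{Preliminaries}

Let $B_r(v)$ be the subformula consisting of the clauses that contain a variable at distance less than $r$ from $v$. The quantity $\eta_r(v)$ depends only on $B_r(v)$ and on the values of $\sigma$ at distance exactly $r$. We call $v$ \emph{$r$-tree-like} if the incidence graph of $B_r(v)$ is acyclic.

\begin{defn}[Fields]
Put $h_r(v)=\ln\frac{\eta_r(v)}{1-\eta_r(v)}\in[-\infty,\infty]$. For a literal $\ell$ on $v$, let $p_r(\ell)\in\{\eta_r(v),1-\eta_r(v)\}$ be the conditional probability that $\ell$ is false.

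The \emph{free} marginal $\eta_r^*(v)$ is the probability that $v$ is $+1$ in a uniform solution of $B_r(v)$ if $v$ is $r$-tree-like, and is $1/2$ otherwise. Define $h^*_r$ and $p_r^*$ from it in the same way.
\end{defn}

The free quantities do not depend on $\sigma$. The field $h_r^*(v)$ is finite, because on a tree both values of the root extend to solutions.

For a clause $a$ containing $v$, let $s_{a,v}=\pm1$ be the sign of $v$ in $a$. Put
\[
P_{a,v}=\prod_\ell p_r(\ell;\Phi-a,\sigma),\qquad P^*_{a,v}=\prod_\ell p^*_r(\ell;\Phi-a),\qquad\varphi(x)=-\ln(1-x),
\]
where the products run over the other $k-1$ literals of $a$. If $v$ is $(r+1)$-tree-like, then summing over its subtrees gives
\begin{equation}\label{e:bp}
h_{r+1}(v)=\sum_{a\ni v}s_{a,v}\,\varphi(P_{a,v}),\qquad h^*_{r+1}(v)=\sum_{a\ni v}s_{a,v}\,\varphi(P^*_{a,v}).
\end{equation}
Infinite terms of opposite signs cannot occur, since $\sigma$ is a solution.

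We use the standard local structure of $\Phi$ for fixed $r$. The ball of radius $r$ around a variable has bounded expected size. The expected number of variables that are not $r$-tree-like is $o(n)$, and so is their expected total degree. Averages of bounded functions of $B_r(v)$ converge in probability to their means on the Galton--Watson formula in which each variable has $\Poi(d)$ child clauses with uniform signs.

The only other outside input is a lower bound on the number of solutions.

\begin{prop}[\cite{ACO08}; see also \cite{CP12}]\label{p:many}
Let $k$ be sufficiently large, let $\alpha\le2^{k-1}$, and let $m$ be admissible. Then w.h.p.
\[
Z(\Phi)\ge2^n(1-2^{-k})^m\exp(-2^{-k/2}n).
\]
\end{prop}

The cited bound has an error exponent of order $k2^{-k}$ in place of $2^{-k/2}$ and is stated at a fixed density. The version above follows because $Z$ decreases when clauses are added.

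The free fields are easy to control. The next lemma is proved in Appendix~\ref{a:calc}.

\begin{lem}[Free fields]\label{l:free}
For all fixed $r\ge0$ and $\eps>0$, w.h.p.
\begin{equation}\label{e:free}
\avg_v\min\{1,|h_r^*(v)|\}\le\frac1k\qquad\text{and}\qquad\avg_v\min\{e^{|h^*_r(v)|},1/\eps\}\le3.
\end{equation}
\end{lem}

\subsection{Non-reconstruction}

\begin{defn}[Marking density and discrepancy]
Put
\[
u_r(v)=2\min\{\eta_r(v),1-\eta_r(v)\},\qquad\delta_r(v)=\min\{1,|h_r(v)-h_r^*(v)|\}.
\]
The \emph{marking density} at depth $r$ is $R_r=R_r(\Phi,\sigma)=\avg_vu_r(v)$. The \emph{discrepancy} is
\[
D_r=\sup_m\ \limsup_{n\to\infty}\ \E\avg_v\delta_r(v)^2,
\]
where the supremum is over admissible sequences.
\end{defn}

Taking the supremum allows us to add or remove a bounded number of clauses and variables. We need two lemmas. The first says that almost every variable is eventually marked.

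\begin{lem}[Marking]\label{l:marking}
There is $r_0=r_0(k)$ such that for every $r\ge r_0$ and every admissible $m$, w.h.p.\ $R_r\ge1-4/k$.
\end{lem}

The second says that from then on the boundary is forgotten at an exponential rate.

\begin{lem}[Contraction]\label{l:contraction}
For every $r\ge r_0$ we have $D_{r+1}\le2^{-k/2}D_r$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{t:below}]
Since $D_{r_0}\le1$, Lemma~\ref{l:contraction} gives $D_r\le2^{-k(r-r_0)/2}$. We have $|\eta_r(v)-\eta_r^*(v)|\le\delta_r(v)$. The marginal $\mu(\sigma_v=+1)$ is the average of $\eta_r(v)$ over $\sigma$, and $\eta_r^*(v)$ does not depend on $\sigma$. Therefore
\[
\xi_r\le2\,\E|\eta_r(v)-\eta_r^*(v)|\le2\bigl(\E\,\delta_r(v)^2\bigr)^{1/2},
\]
and the theorem follows.
\end{proof}

\subsection{Proof of Lemma~\ref{l:marking}}

For $\rho\in[0,1]$ put $y=(k-1)\rho/2$ and
\[
\Psi(\rho)=\exp\Bigl(-\lambda_0e^{-y}-\sqrt{\lambda_0\min\{y,e^{-y}\}}\Bigr).
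\]
Note that $\Psi(\rho)\ge k^{-2}$. This function describes how a marking of density $\rho$ grows in one step.

\begin{lem}\label{l:step}
Suppose that w.h.p.\ $R_r\ge\rho$ for every admissible $m$. Then w.h.p.\ $R_{r+1}\ge(1-2/k)\Psi(\rho)$ for every admissible $m$.
\end{lem}

\begin{lem}\label{l:growth}
For all $\rho\in[0,1-4/k]$ we have $(1-2/k)\Psi(\rho)>\rho$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{l:marking}]
Let $\rho_0=0$ and $\rho_{r+1}=\min\{(1-2/k)\Psi(\rho_r),\,1-4/k\}$. By Lemma~\ref{l:step} and induction, w.h.p.\ $R_r\ge\rho_r$ for each fixed $r$. By Lemma~\ref{l:growth} and compactness, $(1-2/k)\Psi(\rho)-\rho$ is bounded below by a positive constant on $[0,1-4/k]$. Hence $\rho_r=1-4/k$ for all large $r$.
\end{proof}

Lemma~\ref{l:growth} is checked in Appendix~\ref{a:calc}. The rest of this subsection proves Lemma~\ref{l:step}.

\subsubsection{A variable with independent neighbours}

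\begin{lem}\label{l:star}
Let $p\in[0,1]$ be a random variable with $\E p=1/2$ and $\E[2\min\{p,1-p\}]\ge\rho$. Let $Z_+$ and $Z_-$ be independent copies of
\[
\prod_{a=1}^{N}\Bigl(1-\prod_{i=1}^{k-1}p_{a,i}\Bigr),
\]
where $N\sim\Poi(d/2)$ and the $p_{a,i}$ are independent copies of $p$. Then $\E\min\{Z_+,Z_-\}\ge e^{-\lambda}\Psi(\rho)$.
\end{lem}

\begin{proof}
We first mark the inputs. Independently for each input $p$, replace it by $1/2$ with probability $2\min\{p,1-p\}$, and otherwise by the nearer of $0$ and $1$. Then unmark marked inputs independently, sending them to $0$ or $1$ with equal probability, so that an input remains marked with overall probability exactly $\rho$.

Both steps preserve conditional means. Since $Z_\pm$ are multilinear in the inputs and the minimum is concave, Jensen's inequality shows that $\E\min\{Z_+,Z_-\}$ can only decrease. We may therefore assume that $p=1/2$ with probability $\rho$, and that $p=0$ and $p=1$ have probability $(1-\rho)/2$ each.

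Let $P$ be a product of $k-1$ copies of $p$. As $d/2=2^{k-1}\lambda$, we have
\[
\tfrac d2\,\E P=\lambda,\qquad\tfrac d2\,\E P^2=\lambda(1-\rho/2)^{k-1},\qquad\tfrac d2\,\P(P=1)=\lambda(1-\rho)^{k-1}.
\]
Also $2(1-\sqrt{1-P})=P+(1-\sqrt{1-P})^2\le P+P^2$. Hence
\[
\E\sqrt{Z_+Z_-}=\exp\bigl(-d\,\E(1-\sqrt{1-P})\bigr)\ge\exp(-\lambda-\lambda e^{-y}).
\]

Now tilt the measure by $\sqrt{Z_+Z_-}$. The values of $P$ in the two products still form independent Poisson processes, with intensity multiplied by $\sqrt{1-P}$. In particular $P=1$ does not occur. Under the tilted measure $\widetilde\P$, the variable $L=\ln Z_+-\ln Z_-$ has mean zero. Since $\varphi(P)^2\le2P^2$ for $P\le1/2$,
\[
\widetilde\E L^2\le2d\,\E[P^2\ind\{P<1\}]=4\lambda\bigl((1-\rho/2)^{k-1}-(1-\rho)^{k-1}\bigr)\le4\lambda\min\{y,e^{-y}\}.
\]
Finally, by Jensen's inequality,
\[
\E\min\{Z_+,Z_-\}=\E\sqrt{Z_+Z_-}\cdot\widetilde\E e^{-|L|/2}\ge\E\sqrt{Z_+Z_-}\cdot\exp\Bigl(-\tfrac12\sqrt{\widetilde\E L^2}\Bigr).
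\]
Using $\lambda\le\lambda_0$ gives the claim.
\end{proof}

\subsubsection{Adding a variable}

\begin{proof}[Proof of Lemma~\ref{l:step}]
Let $\pi(t)=\sup_m\limsup_n\P(R_{r+1}\le t)$, with the supremum over admissible sequences. We will show that
\begin{equation}\label{e:pi}
(1-1/k)\,\Psi(\rho)\,\pi(t)\le t'\,\pi(t')\qquad\text{whenever }0\le t<t'.
\end{equation}
This suffices. Divide the interval from $(1-\frac2k)\Psi(\rho)$ to $(1-\frac3{2k})\Psi(\rho)$ into $N$ pieces and apply \eqref{e:pi} to each. We get
\[
\pi\bigl((1-2/k)\Psi(\rho)\bigr)\le\Bigl(\frac{1-3/(2k)}{1-1/k}\Bigr)^N,
\]
and the right side tends to zero as $N\to\infty$.

\medskip\noindent\emph{Step 1: the construction.}
Let $\Phi^-\sim\Phi_k(n,m)$, with uniform measure $\mu^-$. Put $K=\lceil d+2^{2k/3}\rceil$ and let $J\sim\Poi(d)$. Form $\Phi^+$, with uniform measure $\mu^+$, by adding a new variable $v$ and the following clauses.
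\begin{itemize}
\item There are $J$ \emph{star clauses}. Each consists of a uniformly signed literal of $v$ and $k-1$ independent uniform old literals.
\item There are $\max\{K-J,0\}$ \emph{padding clauses}. Each consists of $k$ independent uniform old literals.
\end{itemize}
Call the old variables in these clauses \emph{attachment points}. Let $\mathcal N$ be the event that $J\le K$, that the attachment points are distinct and at pairwise distance more than $2r$ in $\Phi^-$, and that at most $\sqrt n$ variables lie within distance $2r+2$ of them. Given $J\le K$, this event fails with probability $o(1)$.

Given $J=j\le K$, and up to the order of the clauses, $\Phi^+$ is within total variation distance $o(1)$ of $\Phi_k(n+1,m+K)$ conditioned on $v$ having degree $j$. The degree of $v$ in that model converges to $\Poi(d)$. Put
\[
F=\E_{\sigma\sim\mu^+}\bigl[\ind\{R_{r+1}(\Phi^+,\sigma)\le t'\}\,u_{r+1}(v)\bigr].
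\]
In $\Phi_k(n+1,m+K)$ the variables are exchangeable, so $u_{r+1}(v)$ may be replaced by its average $R_{r+1}$. Thus
\begin{equation}\label{e:upper}
\E[\ind_{\mathcal N}F]\le t'\pi(t')+o(1).
\end{equation}

\medskip\noindent\emph{Step 2: a lower bound on $F$.}
Fix the formulas and assume $\mathcal N$. Let $U$ be the set of old variables at distance at most $r$ from $v$ in $\Phi^+$. It is a union of balls around the attachment points of the star clauses. No clause of $\Phi^-$ meets two of these balls, and no padding clause meets any of them.

Let $\tau\sim\mu^-$. Given $\tau$ outside $U$, the old literals $\ell$ of the star clauses are independent, and each is false with probability $p_r(\ell;\Phi^-,\tau)$. So the conditional probability that all star clauses are satisfied when $v=\pm1$ is
\[
Z_\pm=\prod_{a:\,s_{a,v}=\mp1}\Bigl(1-\prod_{\ell}p_r(\ell;\Phi^-,\tau)\Bigr),
\]
where $\ell$ ranges over the old literals of $a$. It follows that $\eta_{r+1}(v)=Z_+/(Z_++Z_-)$. Consequently, for any event $\mathcal G$ determined by the old variables outside $U$,
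\begin{equation}\label{e:cavity}
Z(\Phi^+)\,\E_{\mu^+}[\ind_{\mathcal G}\,u_{r+1}(v)]=Z(\Phi^-)\,\E_{\mu^-}\bigl[\ind_{\mathcal G}\,\ind\{\tau\models\text{padding}\}\cdot2\min\{Z_+,Z_-\}\bigr].
\end{equation}

Take $\mathcal G$ to be the event that the values outside $U$ extend to some solution of $\Phi^-$ whose marking density $R_{r+1}$ is at most $t$. Changing values in $U$ and adding the new clauses affects $\eta_{r+1}(w)$ only for $w$ within distance $2r+2$ of an attachment point. Hence, for large $n$, the event $\mathcal G$ implies $R_{r+1}(\Phi^+,\sigma)\le t'$.

Moreover $Z(\Phi^+)/Z(\Phi^-)\le Y_++Y_-$, where $Y_\pm$ is the $\mu^-$-probability that the star clauses are satisfied when $v=\pm1$. So \eqref{e:cavity} gives
\begin{equation}\label{e:lower}
(Y_++Y_-)\,F\ \ge\ \E_{\tau\sim\mu^-}\bigl[\ind\{R_{r+1}(\Phi^-,\tau)\le t\}\,\ind\{\tau\models\text{padding}\}\cdot2\min\{Z_+,Z_-\}\bigr].
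\end{equation}

\medskip\noindent\emph{Step 3: averaging over the new clauses.}
By Proposition~\ref{p:many}, w.h.p.\ $Z(\Phi^-)\ge2^ne^{-0.009n}$. Fix such a $\Phi^-$ for which, in addition, $\P(\mathcal N^c\mid J\le K,\Phi^-)=o(1)$. This also holds w.h.p.

By Hoeffding's inequality, at most $4^ne^{-0.02n}$ pairs of assignments agree on $0.6n$ or more variables. So the fraction $A$ of variables on which two independent samples of $\mu^-$ agree is below $0.6$ with probability $1-o(1)$. Averaging over the star clauses gives
\[
\E Y_\pm=e^{-\lambda},\qquad\E Y_\pm^2=e^{-2\lambda}\,\E\exp(\lambda A^{k-1})\le e^{-2\lambda}\bigl(1+2^{-k/2}+o(1)\bigr).
\]
By Chebyshev's inequality, $Y_++Y_-\le2(1+\frac1{2k})e^{-\lambda}$ except with probability $8k^22^{-k/2}+o(1)$.

Next, $\P(J>K)\le d\,2^{-4k/3}$, and a fixed $\tau$ violates a padding clause with probability at most $2^{-k}\,\E|K-J|\le2^{1-k/3}$. Hence, for each fixed $\tau$, the following all hold except with probability $2^{-k/4}$: the event $\mathcal N$, the bound on $Y_++Y_-$, and $\tau\models\text{padding}$.

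Suppose that $R_r(\Phi^-,\tau)\ge\rho$, which is true w.h.p.\ by assumption. Lemma~\ref{l:star} applies with $p=p_r(\ell;\Phi^-,\tau)$ for a uniform literal $\ell$. Since $\min\{Z_+,Z_-\}\le1$, averaging \eqref{e:lower} yields
\[
\E[\ind_{\mathcal N}F]\ \ge\ \frac{\Psi(\rho)-e^\lambda2^{-k/4}}{1+1/(2k)}\ \P\bigl(R_{r+1}(\Phi^-,\tau)\le t\bigr)-o(1).
\]
The fraction is at least $(1-1/k)\Psi(\rho)$, because $e^\lambda\le k^2$ and $\Psi(\rho)\ge k^{-2}$. Together with \eqref{e:upper}, this proves \eqref{e:pi}.
\end{proof}

\subsection{Proof of Lemma~\ref{l:contraction}}

Fix $r\ge r_0$ and $\eps\in(0,1/k)$. We drop the subscript $r$ from $h,p,\delta$ and their free versions. For a literal $\ell$ on the variable $v$, put $\delta(\ell)=\delta(v)$ and $q(\ell)=\max\{p(\ell),p^*(\ell)\}$. Let $\clip(x)$ be the point of $[-1,1]$ nearest to $x$.

\subsubsection{Good formulas and bad literals}

\begin{defn}
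A solution $\sigma$ of $\Phi$ is \emph{typical} if $R_r(\Phi,\sigma)\ge1-4/k$. A satisfiable formula is \emph{good} if it satisfies \eqref{e:free} and its atypical solutions have $\mu$-measure at most $\eps^2$. For a good formula put
\[
D(\Phi)=\E_{\sigma\sim\mu}\avg_v\delta(v)^2,\qquad T=\frac1{D(\Phi)+\eps}.
\]
\end{defn}

By Lemmas~\ref{l:free} and~\ref{l:marking}, $\Phi$ is good w.h.p. Let $\Phi$ be good and $\sigma$ typical. Then $\avg_v|\eta_r(v)-1/2|\le2/k$, and so $\avg_\ell|q(\ell)-1/2|\le3/k$. This gives the local uniformity estimates
\begin{equation}\label{e:unif}
\avg_\ell q(\ell)^2\le0.26,\qquad\avg_\ell q(\ell)\ind\{\tau\text{ falsifies }\ell\}\le0.26\quad\text{for every assignment }\tau.
\end{equation}
Since $\min\{1,|h(v)|\}\le5|\eta_r(v)-1/2|$, we also have $\avg_v\delta(v)\le11/k$. Hence $D(\Phi)\le12/k$ and $104\le k/13\le T\le1/\eps$.

Adding a clause reweights $\mu$ by a large factor only if all of its literals have small marginals. The next lemma shows that this is rare. Put $\beta=312\cdot0.26^{k-2}$.

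\begin{lem}[Bad literals]\label{l:bad}
Let $\Phi$ be good, and let $b$ be a disjunction of $k-2$ independent uniform literals. Put $\omega(b)=1/\mu(b)$ if $\mu(b)\ge1/T$, and $\omega(b)=0$ otherwise.
\begin{enumerate}
\item We have $\P_b(\mu(b)<1/T)\le\beta\,(D(\Phi)+\eps)$.
\item If $Y(b)\in[0,1]$ and $\E_bY\le0.26^{k-2}$, then $\E_b[\omega Y]\le\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $1\le t\le T$. We claim that at most a $26/t$ fraction of the literals have $\mu(\ell)<1/t$.

The variables with $\mu(\delta(v)=1)>1/2$ make up a fraction at most $2D(\Phi)\le2/t$. For any other variable, $|h(v)|\le|h^*(v)|+1$ with probability at least $1/2$. On that event both of its literals have conditional probability at least $e^{-|h^*(v)|}/4$. So both have marginal at least $e^{-|h^*(v)|}/8$. By \eqref{e:free} and Markov's inequality, this is below $1/t$ for at most a $24/t$ fraction of the variables. The claim follows.

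A disjunction is at least as likely as each of its literals. Therefore
\[
\P_b(\mu(b)<1/t)\le(26/t)^{k-2}\qquad(1\le t\le T).
\]
Taking $t=T\ge104$ gives the bound $26\cdot4^{-(k-3)}/T\le\beta/T$, which is the first assertion. Integrating the same tail gives $\E_b[\omega\ind\{\omega>104\}]\le208\cdot4^{-(k-2)}$. Adding $104\,\E_bY$ proves the second assertion.
\end{proof}

We also need to know how a single clause transmits discrepancy.

\begin{lem}\label{l:clause}
For any literals $\ell_1,\dots,\ell_{k-1}$, put $X=\clip\bigl(\varphi(\prod_ip(\ell_i))-\varphi(\prod_ip^*(\ell_i))\bigr)$. Then
\[
|X|\le2\sum_{i}\delta(\ell_i)\,\Pi_i,\qquad\text{where }\Pi_i=\prod_{j\ne i}q(\ell_j).
\]
\end{lem}

\begin{proof}
We have $|p(\ell)-p^*(\ell)|\le\delta(\ell)$. If $\prod_iq(\ell_i)\le1/2$, the bound follows by changing one factor at a time, since $\varphi$ is $2$-Lipschitz on $[0,1/2]$.

Otherwise every $\Pi_i$ exceeds $1/2$, and it is enough to show $|X|\le\sum_i\delta(\ell_i)$. This is clear if some $\delta(\ell_i)$ equals $1$. If none does, all the fields are finite. With $P=\prod_ip_i$, the derivative of $\varphi(P)$ in the $i$th field has absolute value $P(1-p_i)/(1-P)\le1$, and the bound follows.
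\end{proof}

\subsubsection{Cancellation of signs}

\begin{proof}[Proof of Lemma~\ref{l:contraction}]
For a clause $a\ni v$, put
\[
X_{a,v}=\clip\bigl(\varphi(P_{a,v})-\varphi(P^*_{a,v})\bigr),\qquad S_v=S_v(\Phi,\sigma)=\sum_{a\ni v}s_{a,v}X_{a,v}.
\]
Define
\begin{gather*}
A_m=\E\avg_v\sum_{a\ni v}X_{a,v}^2,\qquad G_m=\E\avg_vS_v\clip(S_v),\\
C_m=\E\avg_v\sum_{a\ni v}s_{a,v}X_{a,v}\clip\bigl(S_v(\Phi-a,\sigma)\bigr).
\end{gather*}
Let $A$, $G$ and $C$ be the suprema over admissible $m$ of their upper limits. Note that $0\le G\le d$.

\medskip\noindent\emph{Step 1: reduction to one clause.}
Let $v$ be $(r+1)$-tree-like. If $|X_{a,v}|<1$ for all $a\ni v$, then $h_{r+1}(v)-h^*_{r+1}(v)=S_v$ by \eqref{e:bp}. Otherwise $\sum_aX_{a,v}^2\ge1$. In both cases
\[
\delta_{r+1}(v)^2\le S_v\clip(S_v)+\sum_{a\ni v}X_{a,v}^2.
\]
For such $v$, removing $a$ does not change $X_{b,v}$ for the other clauses $b\ni v$. So $S_v=S_v(\Phi-a,\sigma)+s_{a,v}X_{a,v}$. Since $\clip$ is $1$-Lipschitz,
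\[
s_{a,v}X_{a,v}\clip(S_v)\le s_{a,v}X_{a,v}\clip\bigl(S_v(\Phi-a,\sigma)\bigr)+X_{a,v}^2.
\]
Sum this over $a\ni v$. Variables that are not tree-like contribute $o(1)$ to all the averages. We obtain
\begin{equation}\label{e:reduce}
D_{r+1}\le G+A,\qquad G\le A+C.
\end{equation}

\medskip\noindent\emph{Step 2: removing the clause.}
By exchangeability, each of $A_m$ and $C_m$ is $km/n$ times the expectation of a single term. In this term $a$ is the last clause and $v$ is a uniformly chosen variable of $a$.

Write $\Phi=\Phi'\wedge a$, where $\Phi'\sim\Phi_k(n,m-1)$ has uniform measure $\mu'$. Write $a=\ell_0\vee a'$, where $\ell_0$ is the literal of $v$ and $a'=\ell_1\vee\dots\vee\ell_{k-1}$. Let $b_i$ be $a'$ with $\ell_i$ deleted. Sampling $\sigma$ from $\mu_\Phi$ is the same as sampling it from $\mu'$ with weight
\[
W=\frac{\ind\{\sigma\models a\}}{\mu'(a)},
\]
where $W=0$ if $\mu'(a)=0$. From now on $p,q,\delta,T$ and $\omega$ refer to $\Phi'$. Then $X=X_{a,v}$ is the quantity in Lemma~\ref{l:clause}. Put $g=\clip(S_v(\Phi',\sigma))$ and $s=s_{a,v}$. We must bound the expectations of $WX^2$ and $WsXg$.

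Both $X^2$ and $sXg$ are at most $1$ in absolute value, and $\E_{\mu'}W\le1$. So we can discard any event determined by $(\Phi',a)$ at the cost of its probability. We discard the event that $\Phi'$ is not good, at cost $o(1)$. We also discard the event that $\mu'(b_i)<1/T$ for some $i$. By Lemma~\ref{l:bad}, this costs at most $k\beta(D_r+\eps)+o(1)$.

On what remains, $W\le1/\mu'(a')\le\omega(b_i)\le1/\eps$ for every $i$. We may therefore discard atypical $\sigma$ at cost $\eps$, and treat $\ell_0,\dots,\ell_{k-1}$ as independent uniform literals at cost $o(1)$. None of the discarded events depends on the sign $s$.

\medskip\noindent\emph{Step 3: the square term.}
Fix a good $\Phi'$ and a typical $\sigma$. By Lemma~\ref{l:clause} and Cauchy--Schwarz,
\[
WX^2\le4k\sum_i\delta(\ell_i)^2\,\Pi_i^2\,\omega(b_i).
\]
The literal $\ell_i$ is independent of $b_i$, and $\E\,\Pi_i^2\le0.26^{k-2}$ by \eqref{e:unif}. So Lemma~\ref{l:bad} bounds the average over $a$ by $4k^2\beta\avg_v\delta(v)^2$. Add the costs from Step 2, let $n\to\infty$, and then let $\eps\to0$. This gives
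\begin{equation}\label{e:A}
A\le5k^2\beta d\,D_r.
\end{equation}

\medskip\noindent\emph{Step 4: the signed term.}
Neither $X$ nor $g$ depends on $s$. Let $W_+$ and $W_-$ be the weights for the two values of $s$, so that the average of $Ws$ over $s$ is $(W_+-W_-)/2$. If $\sigma\models a'$, both weights lie in $[1,1/\mu'(a')]$. Otherwise both lie in $[0,1/\mu'(a')]$. Hence, for every $i$,
\[
|W_+-W_-|\le\frac{\ind\{\sigma\not\models a'\}+1-\mu'(a')}{\mu'(a')}\le\omega(b_i)\bigl(\ind\{\sigma\not\models b_i\}+1-\mu'(b_i)\bigr).
\]
By Lemma~\ref{l:clause}, the average of $WsXg$ over $s$ is at most
\[
|g|\sum_i\delta(\ell_i)\,\Pi_i\,\omega(b_i)\bigl(\ind\{\sigma\not\models b_i\}+1-\mu'(b_i)\bigr)
\]
in absolute value.

For every assignment $\tau$, \eqref{e:unif} gives $\E[\Pi_i\ind\{\tau\not\models b_i\}]\le0.26^{k-2}$. Apply this with $\tau=\sigma$, and also on average over $\tau\sim\mu'$. Since $v$, $\ell_i$ and $b_i$ are independent, Lemma~\ref{l:bad} bounds the average over $a$ by
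\[
2k\beta\,\avg_v|\clip(S_v)|\,\avg_v\delta(v)\ \le\ k\beta\Bigl(\avg_vS_v\clip(S_v)+\avg_v\delta(v)^2\Bigr),
\]
where $S_v=S_v(\Phi',\sigma)$. The sequence $m-1$ is admissible. Adding the costs from Step 2 and taking limits as before, we get
\begin{equation}\label{e:C}
C\le k\beta d\,(G+2D_r).
\end{equation}

\medskip\noindent\emph{Conclusion.}
Put $\kappa=5k^2\beta d$. Since $d\le k2^k$, we have $\kappa\le k^{O(1)}0.52^k$. Combining \eqref{e:reduce}, \eqref{e:A} and \eqref{e:C} gives $G\le2\kappa D_r+\kappa G$. As $G$ is finite, $G\le4\kappa D_r$. Therefore $D_{r+1}\le5\kappa D_r\le2^{-k/2}D_r$.
\end{proof}

\section{Above the threshold}\label{s:above}

In this section $\lambda\ge\ln k+\ln\ln k+3$ and $\alpha\le2^{k-1}$.

\subsection{Further preliminaries}

A variable \emph{supports} a clause if its literal is the only one in the clause that $\sigma$ makes true. The \emph{core} of $(\Phi,\sigma)$ is obtained by starting with all variables and repeatedly deleting one that supports no clause contained in the current set.

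In the \emph{planted model} we choose $\sigma$ uniformly, and then choose $m$ independent uniform clauses satisfied by it. The ratio between the probabilities of $(\Phi,\sigma)$ in our model and in the planted model is $2^n(1-2^{-k})^m/Z(\Phi)$. By Proposition~\ref{p:many}, an event with planted probability at most $e^{-n/k^2}$ has probability $o(1)$ in our model.

\subsection{Reconstruction from the core}

\begin{lem}\label{l:core}
W.h.p.\ the core contains at least $(1-1/k)n$ variables.
\end{lem}

\begin{proof}
Put $s=\lfloor n/(k\ln k)\rfloor$. If at least $s$ variables are deleted, let $S$ consist of the first $s$ of them. Then no variable of $S$ supports a clause whose other variables all lie outside $S$.

For a fixed $S$, a planted clause is of this kind with probability at least
\[
\frac{k}{2^k}\cdot\frac sn\Bigl(1-\frac1{\ln k}-o(1)\Bigr).
\]
By a union bound, the planted probability that such a set $S$ exists is at most
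\[
\binom ns\exp\Bigl(-\lambda s\bigl(1-\tfrac1{\ln k}-o(1)\bigr)\Bigr)\le\exp\Bigl(s\bigl(\ln(ek\ln k)-\lambda(1-\tfrac1{\ln k})+o(1)\bigr)\Bigr)\le e^{-s/2}.
\]
This is at most $e^{-n/k^2}$, so the lemma follows by transfer from the planted model.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:above}]
Let $v$ be an $r$-tree-like variable in the core. It supports a clause that lies inside the core. Each other variable of that clause has a false literal there, so it supports a different clause inside the core. Continuing to depth $r$ gives a subtree in which the boundary values force the value of $v$. Thus $\eta_r(v)=\ind\{\sigma_v=+1\}$.

Write $\mu_v=\mu(\sigma_v=+1)$. By Lemma~\ref{l:core},
\[
\xi_r\ge\E\avg_v2\mu_v(1-\mu_v)-\frac1k-o(1).
\]
The entropy of a coin of bias $x$ is at most $2\ln2\,\sqrt{x(1-x)}$. By subadditivity of entropy and Proposition~\ref{p:many}, w.h.p.
\[
2\ln2\,\avg_v\sqrt{\mu_v(1-\mu_v)}\ge\frac1n\ln Z(\Phi)\ge0.18.
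\]
By Cauchy--Schwarz, $\avg_v2\mu_v(1-\mu_v)\ge0.033$ w.h.p. For large $k$ this gives $\liminf_n\xi_r\ge1/40$.
\end{proof}

\begin{thebibliography}{KMRSZ07}

\bibitem[ACO08]{ACO08} D.~Achlioptas and A.~Coja-Oghlan. Algorithmic barriers from phase transitions. In \emph{FOCS}, 2008.

\bibitem[BS20]{BS20} L.~Budzynski and G.~Semerjian. The asymptotics of the clustering transition for random constraint satisfaction problems. \emph{J. Stat. Phys.}, 2020.

\bibitem[CCG+25]{CCG25} A.~Chatterjee, A.~Coja-Oghlan, C.~Greenhill, V.~Pfenninger, M.~Rolvien, P.~Zakharov and K.~Zampetakis. The random $k$-SAT Gibbs uniqueness threshold revisited. arXiv:2506.01359.

\bibitem[CLW+25]{CLWYY25} Z.~Chen, A.~Lonkar, C.~Wang, K.~Yang and Y.~Yin. Counting random $k$-SAT near the satisfiability threshold. In \emph{STOC}, 2025. arXiv:2411.02980.

\bibitem[CMM22]{CMM22} Z.~Chen, N.~Mani and A.~Moitra. From algorithms to connectivity and back: finding a giant component in random $k$-SAT. arXiv:2207.02841.

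\bibitem[CMR22]{CMR22} A.~Coja-Oghlan, N.~M\"uller and J.~B.~Ravelomanana. Belief Propagation on the random $k$-SAT model. \emph{Ann. Appl. Probab.}, 2022. arXiv:2011.02303.

\bibitem[CP12]{CP12} A.~Coja-Oghlan and A.~Y.~Pachon-Pinzon. The decimation process in random $k$-SAT. \emph{SIAM J. Discrete Math.}, 2012.

\bibitem[GM07]{GM07} A.~Gerschenfeld and A.~Montanari. Reconstruction for models on random graphs. In \emph{FOCS}, 2007.

\bibitem[HLY26]{HLY26} K.~He, Z.~Li and K.~Yang. Fast almost-uniform sampling of random $k$-SAT solutions. arXiv:2610.10474.

\bibitem[KMRSZ07]{KMRSZ07} F.~Krzakala, A.~Montanari, F.~Ricci-Tersenghi, G.~Semerjian and L.~Zdeborov\'a. Gibbs states and the set of solutions of random constraint satisfaction problems. \emph{Proc. Natl. Acad. Sci.}, 2007.

\bibitem[MM06]{MM06} M.~M\'ezard and A.~Montanari. Reconstruction on trees and spin glass transition. \emph{J. Stat. Phys.}, 2006.

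\bibitem[Moi19]{Moi19} A.~Moitra. Approximate counting, the Lov\'asz local lemma, and inference in graphical models. \emph{J. ACM}, 2019.

\bibitem[MRS08]{MRS08} A.~Montanari, F.~Ricci-Tersenghi and G.~Semerjian. Clusters of solutions and replica symmetry breaking in random $k$-satisfiability. \emph{J. Stat. Mech.}, 2008.

\bibitem[MRT11]{MRT11} A.~Montanari, R.~Restrepo and P.~Tetali. Reconstruction and clustering in random constraint satisfaction problems. \emph{SIAM J. Discrete Math.}, 2011.

\bibitem[MS07]{MS07} A.~Montanari and D.~Shah. Counting good truth assignments of random $k$-SAT formulae. In \emph{SODA}, 2007.

\bibitem[RU08]{RU08} T.~Richardson and R.~Urbanke. \emph{Modern Coding Theory}. Cambridge University Press, 2008.

\bibitem[Sly09]{Sly09} A.~Sly. Reconstruction of random colourings. \emph{Comm. Math. Phys.}, 2009.

\bibitem[Tal01]{Tal01} M.~Talagrand. The high temperature case for the random $K$-sat problem. \emph{Probab. Theory Related Fields}, 2001.

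\bibitem[WYYZ26]{WYYZ26} C.~Wang, Y.~Yin, Y.~Yu and Y.~Zhang. Single-variable connectivity in random $k$-SAT. arXiv:2611.05981.

\end{thebibliography}

\appendix

\section{Deferred proofs from Section~\ref{s:below}}\label{a:calc}

\begin{proof}[Proof of Lemma~\ref{l:free}]
Let $H_r$ be the free field at the root of the Galton--Watson formula. Then $H_0=0$ and each $H_r$ is symmetric. By \eqref{e:bp}, $H_{r+1}$ is a sum of $\Poi(d)$ independent terms $\pm\varphi(P)$ with uniform signs. Here $P=p_1\cdots p_{k-1}$, and the $p_i$ are independent copies of $1/(1+e^{H_r})$.

We show by induction that $\E\cosh H_r\le1+2^{-k/2}$. Given this bound for $r$,
\[
\E p_1^2\le\frac14+\frac{\E H_r^2}{16}\le0.26,\qquad\E\frac1{1-p_1}=1+\E\cosh H_r\le3.
\]
We have $\cosh\varphi(P)-1=P^2/(2(1-P))$ and $1-P\ge1-p_1$. Therefore
\[
\E\cosh H_{r+1}=\exp\Bigl(\frac d2\,\E\frac{P^2}{1-P}\Bigr)\le\exp\Bigl(\frac{3d}2\cdot0.26^{k-2}\Bigr)\le1+2^{-k/2}.
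\]
It follows that $\E|H_r|\le(2\cdot2^{-k/2})^{1/2}<1/k$ and $\E e^{|H_r|}<3$. Both averages in \eqref{e:free} are averages of bounded local functions, so the lemma follows from local convergence.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:growth}]
Recall that $y=(k-1)\rho/2$. We consider three ranges.

Suppose that $y\le1/2$, and put $x=\lambda_0y$. We use $e^{-y}\le1-3y/4$, $\sqrt x\le1+x/4$ and $e^{x/2-1}\ge x/2$. These give
\[
\Psi(\rho)\ge e^{-\lambda_0}e^{3x/4-\sqrt x}\ge\frac{e^2}{k\ln k}\cdot\frac x2=\frac{e^2}4\cdot\frac{\lambda_0}{\ln k}\cdot\frac{k-1}k\cdot\rho\ge1.8\,\rho.
\]
Since also $\Psi(0)>0$, the claim holds in this range.

Suppose that $1/2\le y\le4\ln k$. Then $\Psi(\rho)\ge\exp(-0.61\lambda_0-\sqrt{\lambda_0})\ge k^{-2/3}$, whereas $\rho\le8\ln k/(k-1)$.

Finally, suppose that $y\ge4\ln k$. Then $e^{-y}\le k^{-4}$, so $\Psi(\rho)\ge1-1/k$. Hence $(1-2/k)\Psi(\rho)\ge1-3/k>\rho$.
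\end{proof}

\end{document}
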